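\documentclass[11pt]{amsart}
\usepackage{amssymb,bbm,enumitem}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ind}[1]{\mathbbm{1}_{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks[3]

\title{A thermal volume law for the eigenvectors of a quantum spin glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

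\begin{document}

\begin{abstract}
Buzinski and Meckes \cite{BM} proved that the eigenvalue distribution of a
quantum spin glass is almost surely close to Gaussian. This paper is about
the eigenvectors. For the two-body Gaussian model on the complete graph, we
prove that all but a vanishing proportion of the eigenvectors have
entanglement entropy proportional to the size of the subsystem. For
subsystems containing a small fraction of the qubits, the constant of
proportionality is arbitrarily close to its maximal value, as eigenstate
thermalization predicts. The proof rests on an uncertainty principle: if the
spins are partly polarized, then the fields which they exert cannot be known
well enough to keep track of the polarization for a long time.
\end{abstract}

\maketitle

\section{Introduction and statements of results}

In the paper \cite{BM}, Buzinski and Meckes prove that the empirical spectral
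measure of a quantum spin glass is almost surely close to Gaussian,
strengthening results on ensemble averages due to Keating, Linden and Wells
\cite{KLW} and to Erd\H{o}s and Schr\"oder \cite{ES}. These models have a
qubit at each vertex of a graph and a random interaction along each edge.
Here we take the complete graph. Let $Z_{ij}^{ab}$, for $1\le i<j\le n$ and
$1\le a,b\le3$, be independent standard Gaussian random variables, and let
\begin{equation}\label{D:H}
H:=\frac{1}{2\sqrt{3n}}\sum_{i<j}\sum_{a,b=1}^3Z_{ij}^{ab}\sigma_i^a\sigma_j^b,
\end{equation}
where $\sigma_j^a$ is the $a$th Pauli matrix acting on the $j$th factor of
$(\C^2)^{\otimes n}$. The normalization differs from that of \cite{ES,BM} by a
scalar, which does not affect the eigenvectors.

Non-interacting qubits also have a Gaussian spectral measure, and so Keating,
Linden and Wells \cite{KLW2} looked to the eigenvectors for the effect of the
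interaction. For a unit vector $\psi$ and $A\subseteq\{1,\ldots,n\}$, let
$\rho_A$ be the reduced density matrix of $\psi$ on $A$. The entanglement
entropy is
\[S_A(\psi):=-\tr(\rho_A\log_2\rho_A)\in[0,|A|].\]
It vanishes for product vectors, whereas for a uniformly random vector it is
$|A|-O(1)$ if $|A|\le n/2$ \cite{Page}. The eigenstate thermalization
hypothesis \cite{Deu,Sre} says that the eigenvectors of a generic interacting
Hamiltonian look like thermal states on small subsystems. In its entropic
form (see \cite{Deu2,GG}), it says that $S_A/|A|$ is the thermodynamic
entropy density when $A$ is a small part of the system. Almost all
eigenvectors correspond to infinite temperature, and for them the prediction
is that $S_A\approx|A|$.

Our main result proves this prediction for \eqref{D:H}. We fix an orthonormal
eigenbasis of $H$, chosen according to Haar measure within any degenerate
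eigenspace.

\begin{thm}\label{T:main}
Let $\psi$ be chosen uniformly from the eigenbasis of $H$, and let
$A_n\subseteq\{1,\ldots,n\}$ be deterministic sets with $1\le|A_n|\le n/2$.
\begin{enumerate}[label=(\alph*)]
\item\label{P:sharp} For every $\delta>0$ there is an $\epsilon>0$, depending
only on $\delta$, such that if $|A_n|\le\epsilon n$, then
\[\P\big[S_{A_n}(\psi)\ge(1-\delta)|A_n|\big]\xrightarrow{n\to\infty}1.\]
\item\label{P:small} If $|A_n|=o(n)$, then $S_{A_n}(\psi)/|A_n|\to1$ in
probability.
\item\label{P:volume} There is a universal constant $c>0$ such that
\[\P\big[S_{A_n}(\psi)\ge c|A_n|\big]\xrightarrow{n\to\infty}1.\]
\end{enumerate}
\end{thm}

By Markov's inequality these are statements about individual Hamiltonians:
with probability tending to one, the exceptional eigenvectors make up a
vanishing proportion of the basis.

The closest earlier result is in \cite{KLW2}. For a translation invariant
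chain, and a basis of joint eigenvectors of the Hamiltonian and the
translation, the average of $\tr\rho_A^2$ for a block of $l$ qubits is at most
$2^{-l}+2^l/n$. This gives nearly maximal entropy for blocks of size up to
about $\frac12\log_2n$. That proof, like the proof of weak eigenstate
thermalization in \cite{BKL}, depends on the translation symmetry, and
\cite{KLW2} gives numerical evidence that the symmetry is unnecessary. For
larger subsystems, the analog of Theorem \ref{T:main} for the average entropy
is known for translation invariant free fermions \cite{VHBR}, whose
eigenvectors are explicit. For interacting systems there are numerical and
heuristic results; see \cite{GG,HG}. Recent rigorous work on entanglement in
quantum spin glasses \cite{AG,AGK} concerns the complexity of states near the
ground energy. To our knowledge, no lower bound of order $n$ was known for the
typical eigenvectors of any non-integrable system of qubits with two-body
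interactions.

We deduce Theorem \ref{T:main} from a statement about the dynamics
$X(t):=e^{\ii tH}Xe^{-\ii tH}$. Write $\tau:=2^{-n}\tr$. A \emph{dominated
ensemble} is a sequence, indexed by infinitely many $n$, of random pairs
$(Z,\psi)$ with expectation denoted $\bE$, such that for some constant $K$,
\begin{equation}\label{D:dominated}
\|\psi\|\le K\qquad\text{and}\qquad\bE\ip{\psi}{Y\psi}\le K\,\E\tau(Y)
\end{equation}
for every positive semidefinite matrix function $Y=Y(Z)$. On the right, $Z$ is
Gaussian. For example, $\psi$ may be drawn uniformly from any orthonormal
basis, which may depend on $H$ in any way. The mean polarization of $\psi$ at
time $t$ is
\[\mathfrak m_t(\psi):=\frac1n\sum_{j=1}^n\big|\ip{\psi}{\sigma_j(t)\psi}\big|,
\qquad\sigma_j:=(\sigma_j^1,\sigma_j^2,\sigma_j^3).\]

\begin{thm}\label{T:depolarization}
For every $\gamma>0$ there is a $T\in\N$ such that every dominated ensemble of
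unit vectors satisfies
\[\limsup_{n\to\infty}\ \min_{l\in\{1,\ldots,T\}}\bE\,\mathfrak m_l(\psi)\le\gamma.\]
\end{thm}

The paper is organized as follows. Section \ref{S:locality} uses the Wiener
chaos expansion to control the spreading of operators. In Section
\ref{S:entropy}, Theorem \ref{T:main} is reduced to Theorem
\ref{T:depolarization}: if an eigenvector has an entropy deficit, then
measuring a few qubits polarizes it, and this can be done at many times at
once. Section \ref{S:density} shows by a positive commutator method that a
spin precessing in a self-consistent Gaussian field has a bounded spectral
density. Section \ref{S:limit} identifies this precession as the local limit
of the dynamics, and proves the uncertainty principle for the field. Theorem
\ref{T:depolarization} is proved in Section \ref{S:prediction}, and Section
\ref{S:remarks} contains some remarks on what remains open.

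\subsection*{Notation and Conventions}
We set $Z_{ji}^{ba}:=Z_{ij}^{ab}$ and $Z_{ii}^{ab}:=0$, so that $Z$ is a
symmetric $3n\times3n$ matrix. We use the standard fact that
$\P[\|Z\|>C\sqrt n+t]\le e^{-ct^2}$. With
$h_j^c:=(3n)^{-1/2}\sum_{i,b}Z_{ji}^{cb}\sigma_i^b$, one has
\begin{equation}\label{E:motion}
\frac{d}{dt}\sigma_j(t)=h_j(t)\times\sigma_j(t),\qquad
\frac1n\sum_{j,c}(h_j^c)^2\le\frac{\|Z\|^2}{n}.
\end{equation}
For $v\in\R^3$, $v^\times$ is the matrix of $y\mapsto v\times y$, and
$e_1,e_2,e_3$ is the standard basis. A \emph{string} is a tensor product of
Pauli matrices and identities, and its \emph{weight} is the number of
non-identity factors. For a matrix function of $Z$, we write
$\|X\|_p:=(\E\tau|X|^p)^{1/p}$. Since
$2|\ip{\psi}{X\psi}|\le\ip{\psi}{(|X|+|X^*|)\psi}$, a dominated ensemble
satisfies
\begin{equation}\label{E:L1}
\bE|\ip{\psi}{X\psi}|\le K\|X\|_1\le K\|X\|_2.
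\end{equation}
Entropies are in bits, and we refer to \cite{Wil} for the standard entropy
inequalities. Constants $C,c$ may change from line to line. They are
independent of $n$, but may depend on fixed data such as a finite set of
times.

\section{Locality estimates in Wiener chaos}\label{S:locality}

Index the couplings by the strings $P$ of weight two, so that
$H=(12n)^{-1/2}\sum_PZ_PP$. Write $\partial_P:=\partial/\partial Z_P$. Then
$Z_P=\partial_P+\partial_P^*$ in Gaussian $L^2$. The products
$\mathrm{He}_{\mathbf k}(Z)Q$ of a normalized Hermite polynomial and a string
form an orthonormal basis for $\|\cdot\|_2$. Let $\cN$ multiply such a product
by $|\mathbf k|=\sum_Pk_P$, so that
$\sum_P\|\partial_PX\|_2^2=\|\cN^{1/2}X\|_2^2$.

Say that $X$ has \emph{type} $w$ if, for some string $Q_0$ of weight at most
$w$, it lies in the closed span of the products
$\mathrm{He}_{\mathbf k}(Z)Q_0\prod_PP^{k_P}$. The string in such a product
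has weight at most $w+2|\mathbf k|$. The first lemma is a bound on operator
growth, in the spirit of Lucas's bound for the SYK model \cite{Luc}.

\begin{lemma}\label{T:growth}
There is a universal $C$ such that if $X$ has type $w\ge1$ and $0<\theta\le1$,
then $X(t)$ has type $w$, and with $\theta_t:=\theta e^{-C|t|}$,
\[\big\|e^{\theta_t(\cN+w)}X(t)\big\|_2\le\big\|e^{\theta(\cN+w)}X\big\|_2.\]
\end{lemma}

\begin{proof}
We have $[H,\cdot\,]=A+A^*$, where
$A:=(12n)^{-1/2}\sum_P\partial_P[P,\cdot\,]$ lowers $\cN$ by one. Both $A$ and
$A^*$ preserve the span associated to $Q_0$. A string of weight $r$ fails to
commute with at most $9nr$ of the $P$. So for $X,Y$ in this span, the
Cauchy--Schwarz inequality gives
\[|\ip{Y}{AX}|\le C\|(\cN+w)^{1/2}Y\|_2\,\|\cN^{1/2}X\|_2.\]
For $t\ge0$ and $Y_t:=e^{\theta_t(\cN+w)}X(t)$, it follows that
\[\frac{d}{dt}\|Y_t\|_2^2\le\big(2\dot\theta_t+C'\sinh\theta_t\big)
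\|(\cN+w)^{1/2}Y_t\|_2^2\le0\]
if $C$ is large enough. The differentiation is justified for polynomial $X$:
for fixed $n$, $A$ and $A^*$ are bounded relative to $(\cN+1)^{1/2}$, so the
Taylor series of $X(t)$ converges in all of these norms. General $X$ follow by
approximation, and $t<0$ is the same.
\end{proof}

\begin{lemma}\label{T:commutator}
Let $i\ne j$ and $D_{ij}:=\ii\sqrt n\,[\sigma_i^a(s),\sigma_j^b(t)]$. Uniformly
for $s,t$ in a bounded interval,
\[\|(\cN+1)^{1/2}\sigma_j^b(t)\|_2+\|(\cN+1)^{1/2}D_{ij}\|_2\le C.\]
\end{lemma}

\begin{proof}
Lemma \ref{T:growth} bounds the first term. For $X:=\sigma_j^b(t-s)$ and small
$\theta$, it also gives
\[\sum_{i\ne j}\big\|e^{\theta\cN}[\sigma_i^a,X]\big\|_2^2
\le4\big\|(2\cN+1)^{1/2}e^{\theta\cN}X\big\|_2^2\le C.\]
The terms on the left are equal by symmetry. Now apply Lemma \ref{T:growth} at
time $s$ to $[\sigma_i^a,X]$, which has type $2$.
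\end{proof}

Let $\cA_0$ be the algebraic free product of copies of the $2\times2$
matrices, one for each $t\ge0$, with Pauli generators $\sigma^a(t)$. For
$x\in\cA_0$, let $x_j$ be the matrix obtained by substituting $\sigma_j^a(t)$
for $\sigma^a(t)$. For $u\ge0$, let $\nabla_u^c$ be the derivation of $\cA_0$
with
\[\nabla_u^c\sigma^a(t):=\ind{u<t}\,\tfrac{\ii}{2}[\sigma^c(u),\sigma^a(t)].\]
Write $\partial:=\partial/\partial Z_{ji}^{cb}$. By Duhamel's formula, for
every site $k$,
\begin{equation}\label{E:duhamel}
\sqrt{3n}\,\partial\sigma_k^a(t)
=\frac{\ii}{2}\int_0^t\big[\sigma_j^c(u)\sigma_i^b(u),\sigma_k^a(t)\big]\,du.
\end{equation}
Together with Lemma \ref{T:commutator}, this shows that for $x,y\in\cA_0$ and
distinct $i,j,k$,
\begin{equation}\label{E:calculus}
[x_i,y_j]\approx0,\qquad
\sqrt{3n}\,\partial x_j\approx\int_0^\infty\sigma_i^b(u)(\nabla_u^cx)_j\,du,\qquad
\sqrt{3n}\,\partial x_k\approx0,
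\end{equation}
where $\approx$ denotes an error of $O(n^{-1/2})$ in $\|\cdot\|_2$.

The next lemma allows a Gaussian integration by parts even though $\psi$
depends on $Z$ arbitrarily. It is proved by counting four-cycles, as in the
theory of quasirandom graphs \cite{CGW}.

\begin{lemma}\label{T:parts}
Fix $x,y\in\cA_0$ and $b,c$, and let $F_{ij}:=\sqrt n\,[x_i,y_j]$. For every
dominated ensemble,
\[\bE\sup_{|u_i|,|v_j|\le1}\left|\frac1{n^2}\sum_{i\ne j}u_iv_j
\Big\langle\psi,\Big(Z_{ji}^{cb}F_{ij}
-\frac{\partial F_{ij}}{\partial Z_{ji}^{cb}}\Big)\psi\Big\rangle\right|
\xrightarrow{n\to\infty}0.\]
\end{lemma}

\begin{proof}
Let $E_{ij}$ be the matrix in the inner parentheses. For an edge $e$, let
$\E_e$ denote integration over its nine couplings. Gaussian integration by
parts gives $\E_{\{i,j\}}E_{ij}=0$.

Call an array $(Y_{ij})_{i\ne j}$ \emph{tame} if it is covariant under
permutations of the sites, and if the operator norm of $Y_{12}$ and the sum
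$\sum_P\|\partial_PY_{12}\|_2^2$ are uniformly bounded. Tameness is preserved
by sums, by products, and by $\E_{\{i,j\}}$. By Lemma \ref{T:commutator}, words
in the $\sigma_i^a(s)$ and $\sigma_j^b(t)$ are tame. By \eqref{E:duhamel}, so is
$\partial F_{ij}/\partial Z_{ji}^{cb}$.

The matrix $F_{ij}$ is a finite linear combination of terms $WD_{ij}W'$, where
$W,W'$ are such words. Let $\varphi_r$ be the nearest-point map onto $[-r,r]$.
A $1$-Lipschitz function is $1$-Lipschitz on Hermitian matrices in the
Hilbert--Schmidt norm, so $\varphi_r(D_{ij})$ and $\varphi_r(Z_{ji}^{cb})$ are
tame. Moreover $\|D_{ij}-\varphi_r(D_{ij})\|_1\le\|D_{ij}\|_2^2/r$. Truncate
first $Z_{ji}^{cb}$ and then $D_{ij}$, and recenter. For any $\eta>0$, this
produces a tame array with
\[\|E_{ij}-Y_{ij}\|_1\le\eta,\qquad\E_{\{i,j\}}Y_{ij}=0.\]
By \eqref{E:L1}, it suffices to prove the lemma with $Y$ in place of $E$.

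Let $\mathbf Y$ be the block matrix $(Y_{ij}/n)$, with zero diagonal, and let
$\tr_n$ be the sum of the diagonal blocks. By Jensen's inequality, the fourth
power of the supremum is at most
$C\ip{\psi}{\tr_n[(\mathbf Y^*\mathbf Y)^2]\psi}$. The expectation of this is at
most
\[\frac{C}{n^4}\sum_{i,j,i',j'}\E\tau\big(Y_{ij}^*Y_{ij'}Y_{i'j'}^*Y_{i'j}\big).\]
Terms with a repeated index contribute $O(1/n)$. For the others let
$e=\{i,j\}$, and let $Y'$ be one of the last three factors. The permutations
fixing the indices of $Y'$ move $e$ to at least $n-2$ different edges. The
Gaussian Poincar\'e inequality thus gives $\|Y'-\E_eY'\|_2^2\le C/n$. Since
$\E_eY_{ij}=0$, the term is $O(n^{-1/2})$.
\end{proof}

\section{From an entropy deficit to polarization}\label{S:entropy}

In this section we prove Theorem \ref{T:main}, assuming Theorem
\ref{T:depolarization}. Measuring a random number of sites and applying the
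chain rule is a standard device; see in particular Brand\~ao and Harrow
\cite{BH}.

Let $s_\phi(k)$ be the average of $S_A(\phi)$ over the sets of size $k$. It is
concave in $k$ by strong subadditivity, and $s_\phi(k)=s_\phi(n-k)$. A
\emph{test} is a list $(i_q,a_q)_{q\le m}$ of distinct sites together with
axes, and a \emph{random test} is uniformly distributed. Given a test, let
$p_\phi^t$ be the joint law on $\{\pm1\}^m$ of the commuting observables
$\sigma_{i_q}^{a_q}(t)$ in the state $\phi$.

\begin{lemma}\label{T:deficit}
For each $\delta>0$ there is a $\gamma\in(0,\frac13)$ with the following
property. If $1\le k\le\gamma m$, $k+m\le n$ and $s_\phi(k)\le(1-\delta)k$,
then for a random test the expected entropy of $p_\phi^0$ is at most
$(1-2\gamma)m$.
\end{lemma}

\begin{proof}
Let $A$ be a random set of size $k$ and $i\notin A$ a random site. The
expected conditional entropy $S(i|A)$ is
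$s_\phi(k+1)-s_\phi(k)\le s_\phi(k)/k\le1-\delta$. Since $|S(i|A)|\le1$, with
probability at least $\delta/4$ we have $S(i|A)\le1-\delta/2$. By the
Alicki--Fannes inequality \cite{AF}, $S(i|A)$ has a modulus of continuity in
trace norm which does not depend on $|A|$. On this event,
$\rho_{A\cup\{i\}}-\frac12I\otimes\rho_A$ therefore has trace norm at least
$c(\delta)$.

This difference is the sum of the three corresponding differences obtained
after measuring $\sigma_i^1$, $\sigma_i^2$ or $\sigma_i^3$. By Pinsker's
inequality, the outcome $x$ for a random axis thus has expected conditional
entropy $S(x|A)\le1-3\gamma$, for some $\gamma=\gamma(\delta)>0$.

Now choose $A$ at random disjoint from the test. Subadditivity of conditional
entropy and Holevo's bound give
\[S(x_1,\ldots,x_m)=S(x_1,\ldots,x_m|A)+I(x_1,\ldots,x_m:A)
\le\sum_{q=1}^mS(x_q|A)+k.\]
Taking expectations completes the proof.
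\end{proof}

We also need to know that measurements at different times hardly disturb each
other. For $\cX\subseteq\{\pm1\}^m$, let $\cX^\alpha$ be the set of points
within Hamming distance $\alpha m$ of $\cX$.

\begin{lemma}\label{T:disturbance}
For each $T\in\N$ and $\alpha>0$ there is a $\kappa\in(0,\frac12)$ such that
the following holds with $m=\lfloor\kappa n\rfloor$. Let $U$ be a product of at
most $T$ matrices $Q(l)$, where each $Q$ is a deterministic string of weight at
most $m$ and $0\le l\le T$. Let $(Z,\phi)$ be a dominated ensemble of unit
vectors, and take an independent random test. Then for $0\le t\le T$, and any
random set $\cX$, which may depend on all of these variables,
\[\bE\,p_{U\phi}^t(\cX^\alpha)\ge\bE\,p_\phi^t(\cX)-o(1),\]
uniformly in $U$ and $\cX$.
\end{lemma}

\begin{proof}
Replacing $\phi$ by $e^{-\ii tH}\phi$ and $U$ by $U(-t)$, we may take $t=0$.
Then $U$ is obtained from the identity by multiplying by strings and evolving,
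for a total time of at most $2T^2$. All of the intermediate matrices have type
$Tm$. Lemma \ref{T:growth} gives $\|e^{\theta\cN}U\|_2\le e^{Tm}$ for some
$\theta=\theta(T)>0$.

Choose $\eta>0$ with $2\eta^\alpha\le\frac18$. The part of $U$ spanned by
strings of weight more than $\eta n$ has squared norm at most
$e^{2Tm-\theta(\eta n-Tm)}$, and this is at most $8^{-m}$ if $\kappa$ is small.
A string of weight at most $\eta n$ meets the test in more than $\alpha m$
sites with probability at most $2^m\eta^{\alpha m}\le8^{-m}$. So if $U'$ is the
part of $U$ spanned by the strings which meet the test in more than $\alpha m$
sites, then the average of $\|U'\|_2^2$ over the test is at most
$2\cdot8^{-m}$.

Let $\Pi_x$ be the projection for the outcome $x$, and let $\Pi$ and $\Pi'$ be
the projections for $\cX$ and $\cX^\alpha$. Then
$\Pi U^*(I-\Pi')=\Pi U'^*(I-\Pi')$, and hence
\[\|\Pi\phi\|\le\|\Pi'U\phi\|+
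\Big(2^m\sum_x\|U'^*\Pi_xU\phi\|^2\Big)^{1/2}.\]
By \eqref{D:dominated}, the last term has mean square at most $2K4^{-m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Fix $\delta\in(0,1)$ and take $\gamma$ from Lemma \ref{T:deficit}. Let $T$ be
given by Theorem \ref{T:depolarization} for the constant $\gamma^2/5$. Choose
$0<\alpha\le\gamma^2/24$ so small that a Hamming ball of radius $\alpha m$ has
at most $2^{\gamma m/2}$ points. Take $\kappa$ and $m$ from Lemma
\ref{T:disturbance}, and put $k:=\lfloor\gamma m\rfloor$. We claim that
\begin{equation}\label{E:claim}
\P\big[s_\psi(k)\le(1-\delta)k\big]\xrightarrow{n\to\infty}0.
\end{equation}
Suppose instead that this probability is bounded below along a subsequence.
Conditioning on the event gives a dominated ensemble, whose expectation we
denote by $\bE$.

Starting from $\psi^0:=\psi$, make the following measurements for
$l=1,\ldots,T$. Choose an independent random test and an independent uniform
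$r\in\{0,\ldots,m-1\}$. Measure $\sigma_{i_q}^{a_q}(l)$ for $q\le r$ in the
state $\psi^{l-1}$, and let $\psi^l$ be the resulting unit vector. Put
\[V_{l,j}:=\ip{\psi^l}{\sigma_j(l)\psi^l}\in\R^3.\]
Averaging $\psi^l\psi^{l*}$ over the outcomes has the same effect as
conjugating $\psi^{l-1}(\psi^{l-1})^*$ by $Q(l)$, where $Q$ is the product of a
uniformly random subset of the $\sigma_{i_q}^{a_q}$, $q\le r$. In particular,
each $(Z,\psi^l)$ is a dominated ensemble.

We first show that the $V_{l,j}$ are not small. Consider the test at stage $l$.
Since $\psi$ is an eigenvector, $p_\psi^l=p_\psi^0$. Let
\[\cX:=\big\{x:p_\psi^0(x)\ge2^{-(1-\gamma)m}\big\}.\]
The entropy of $p_\psi^0$ is at least $(1-p_\psi^0(\cX))(1-\gamma)m$, so
$\bE\,p_\psi^l(\cX)\ge\gamma$ by Lemma \ref{T:deficit}. Let $p'$ be the average
of $p_{\psi^{l-1}}^l$ over the earlier stages. It is an average of laws
$p_{U\psi}^l$ with $U$ as in Lemma \ref{T:disturbance}, so
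$\bE\,p'(\cX^\alpha)\ge\gamma-o(1)$. Since
$|\cX^\alpha|\le2^{(1-\gamma/2)m}$, the expected entropy of $p'$ is at most
\[1+m-\tfrac{\gamma}{2}m\,\bE\,p'(\cX^\alpha)\le\big(1-\tfrac{\gamma^2}{3}\big)m\]
for large $n$. By concavity, the same bound holds for $p_{\psi^{l-1}}^l$.

By the chain rule, the expected entropy of the outcome $x_{r+1}$, given the
test and all earlier outcomes, is thus at most $1-\gamma^2/3$. The conditional
mean of $x_{r+1}$ is $V_{l,i_{r+1}}^{a_{r+1}}$, and a sign with mean $v$ has
entropy at least $1-v^2$. Given $\psi^l$ and the first $r$ entries of the test,
the pair $(i_{r+1},a_{r+1})$ is uniform among $3(n-r)\ge3n/2$ possibilities.
Therefore
\begin{equation}\label{E:polarized}
\bE\,\frac1n\sum_j|V_{l,j}|^2\ge\frac{\gamma^2}{2}.
\end{equation}

Next we show that this polarization survives the later stages. Take one more
independent random test, and let
$F(x):=\frac3m\sum_qV_{l,i_q}^{a_q}x_q\in[-3,3]$. For any $\phi$, the average
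of $\int F\,dp_\phi^l$ over this test is
$\frac1n\sum_jV_{l,j}\cdot\ip{\phi}{\sigma_j(l)\phi}$. Changing $\alpha m$
coordinates changes $F$ by at most $6\alpha$. Apply Lemma \ref{T:disturbance}
to $\phi=\psi^l$ and the sets $\{F\ge\lambda\}$, with $U$ the product of the
strings from the later stages, and integrate over $\lambda$. With
\eqref{E:polarized}, this gives
\[\bE\,\mathfrak m_l(\psi^T)
\ge\bE\,\frac1n\sum_jV_{l,j}\cdot\ip{\psi^T}{\sigma_j(l)\psi^T}
\ge\frac{\gamma^2}{2}-6\alpha-o(1)\ge\frac{\gamma^2}{4}-o(1)\]
for every $l\le T$. This contradicts the choice of $T$ and proves
\eqref{E:claim}.

Put $\epsilon:=\gamma\kappa/2$. By \eqref{E:claim} and the concavity and
symmetry of $s_\psi$, with probability tending to one,
\begin{equation}\label{E:profile}
s_\psi(j)\ge(1-\delta)\min(j,\epsilon n)\qquad\text{for all }j\le n/2.
\end{equation}
The law of $\psi$ is invariant under permutations of the sites, so we may
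replace $A_n$ by an independent random set $A$ of the same size. By passing to
subsequences, it is enough to treat two cases.

If $|A_n|\to\infty$, note that exchanging one element of $A$ changes $S_A$ by
at most $2$. Revealing the elements one at a time shows that the variance of
$S_A(\psi)$ given $\psi$ is $O(|A|)$, so $S_A(\psi)=s_\psi(|A|)+o(|A|)$ in
probability. If $|A_n|$ is bounded, then \eqref{E:profile} applies with every
$\delta$, and so $\E S_A(\psi)/|A|\to1$. Since $S_A\le|A|$, the convergence
holds in probability.

Part \ref{P:sharp} now follows from \eqref{E:profile} with $\delta/2$ in place
of $\delta$, and it implies part \ref{P:small}. Part \ref{P:volume} follows by
taking $\delta=\frac12$ and $c=\epsilon/2$.
\end{proof}

\section{The self-consistent precession}\label{S:density}

Let $G$ be a continuous covariance kernel on $[0,\infty)$, and let
$h^1,h^2,h^3$ be independent centered Gaussian processes with covariance $G$.
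Define random rotations $R(t)$ by
\begin{equation}\label{D:R}
\dot R(t)=h(t)^\times R(t),\qquad R(0)=I.
\end{equation}
We call $R$ a \emph{self-consistent precession} if
$G(s,u)=\frac13\E\tr[R(s)R(u)^T]$. In the physics literature this is the
mean-field description of spins at infinite temperature \cite{FIK,GBHYU}. The
main result of this section is the following.

\begin{prop}\label{T:density}
For a self-consistent precession, $G(s,u)=\int e^{-\ii(s-u)x}\varrho(x)\,dx$
for a bounded probability density $\varrho$. Consequently, for every
$\chi\in L^2[0,\infty)$ and every random $3\times3$ matrix $Y$,
\begin{equation}\label{E:bessel}
\E\left|\int_0^\infty\chi(u)R(u)\,du\right|^2\le C\|\chi\|_{L^2}^2,\qquad
\int_0^\infty\big|\E\tr[Y^TR(u)]\big|^2du\le C\,\E|Y|^2.
\end{equation}
\end{prop}

The first bound in \eqref{E:bessel} follows from the boundedness of $\varrho$
by Plancherel's theorem, and the second is its dual. To bound $\varrho$, we
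realize it as a spectral density.

Let $\Gamma$ denote the symmetric Fock space, $d\Gamma$ second quantization,
and $a(\cdot)$ the annihilation operators \cite[Section X.7]{RS}. Define a
graded Hilbert space $\cK=\bigoplus_{k\ge1}\cK_k$ recursively by
\[\cK=\C^{3\times3}\otimes\Gamma(\C^3\otimes\cK),\]
where a vector with $N$ particles of degrees $k_1,\ldots,k_N$ has degree
$1+\sum k_i$. Each $\cK_k$ is finite-dimensional and is determined by those of
lower degree. Let $\cD$ be the degree operator and $N$ the particle number.
The factor $\C^{3\times3}$ has inner product $\frac13\tr(X^*Y)$. Let
$\xi\in\cK_1$ be the identity matrix tensored with the vacuum.

Let $J^c$ be left multiplication by $\ii e_c^\times$ on the first factor; these
are spin $1$ operators. Let $B^c:=a(e_c\otimes\xi)$. For an operator $A$ on
$\cK$, abbreviate $d\Gamma(I\otimes A)$ to $d\Gamma(A)$. Define, again by
recursion on the degree,
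\[L:=J\cdot B+d\Gamma(L),\qquad\cL:=L+L^*,\qquad M:=[L,L^*].\]
Then $L$ lowers the degree by one, $L\xi=0$, and $M$ preserves the degree. For
$W\ge0$, write $A\prec W$ if $|\ip{x}{Ay}|\le\|W^{1/2}x\|\,\|W^{1/2}y\|$ for
all $x,y$ of finite degree. This relation is preserved by sums and by
$d\Gamma$.

\begin{lemma}\label{T:positive}
$\cD\le M\le3\cD-1$, \ $L\prec C\cD$, \ and \ $[L,M]\prec C\cD^{3/2}$.
\end{lemma}

\begin{proof}
Since $L\xi=0$, the operator $d\Gamma(L)$ commutes with each $B^{c*}$. Hence
\[M=d\Gamma(M)+2+\Theta,\qquad
\Theta:=\sum_{a,c}[J^a,J^c]B^{c*}B^a=J\cdot\ell.\]
Here $\ell$ is the total spin of the $N_0:=\sum_cB^{c*}B^c$ particles in the
spin $1$ space $\C^3\otimes\xi$. By addition of angular momenta,
$-N_0-1\le\Theta\le N_0$.

On $\cK_1$ we have $M=2$. If the first pair of bounds holds in degrees less
than $k$, then on $\cK_k$,
\[(k-1)+N_0\le d\Gamma(M)\le3(k-1)-N,\]
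and so the bounds hold in degree $k$. Next,
$\|L|_{\cK_{k+1}}\|^2=\|L^*|_{\cK_k}\|^2\le\|L|_{\cK_k}\|^2+3k$, which gives
$L\prec C\cD$.

Finally,
\[[L,M]=d\Gamma([L,M])+2J\cdot B+[J\cdot B,\Theta]+[d\Gamma(L),\Theta],\]
and $[d\Gamma(L),B^a]=-a(e_a\otimes L^*\xi)$. The last three terms are thus
fixed polynomials of degree at most three in creation and annihilation
operators, so their sum is $\prec C(N+1)^{3/2}$. If $k=1+\sum k_i$, then
\[(N+1)^{3/2}+\sum_{i=1}^N(2k_i-1)^{3/2}\le(2k-1)^{3/2}.\]
It follows by induction that $[L,M]\prec C(2\cD-1)^{3/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{T:density}]
By Lemma \ref{T:positive}, $\|\cL^rx\|\le C_x^{r+1}r!$ for $x$ of finite degree.
So $\cL$ is essentially self-adjoint by Nelson's theorem
\cite[Theorem X.39]{RS}, and $g(t):=\ip{\xi}{e^{-\ii t\cL}\xi}$ is bounded and
analytic in a strip about the real axis.

We first show that $G(s,u)=g(s-u)$. For $s\ge u$, the Dyson series of
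\eqref{D:R} and Wick's formula give
\begin{equation}\label{E:wick}
G(s,u)=\sum_{r\ge0}\ \int_{s>t_1>\cdots>t_{2r}>u}\ \sum_\pi w_\pi
\prod_{\{a<b\}\in\pi}G(t_a,t_b)\,dt.
\end{equation}
Here $\pi$ runs over the pairings of $\{1,\ldots,2r\}$, and $w_\pi$ is the sum
of $\frac13\tr(e_{c_1}^\times\cdots e_{c_{2r}}^\times)$ over the labels which
agree on each pair, so that $|w_\pi|\le3^r$. Expanding
$\cL=d\Gamma(\cL)+J\cdot(B+B^*)$ about its first term shows that $g(s-u)$
satisfies \eqref{E:wick} as a formal power series in $s-u$. After rescaling
the simplex, both sides are analytic in the strip, so the equation holds for
all $s\ge u$. Now let $\Delta(t)$ be the supremum of $|G(s,u)-g(s-u)|$ over
$0\le s-u\le t$. Since $|G|,|g|\le1$, subtracting the two series gives
$\Delta(t)\le C\int_0^t\Delta$ on each bounded interval. Thus $\Delta=0$.

It remains to show that $\ip{\xi}{(\cL-z)^{-1}\xi}$ is bounded for $\im z>0$.
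We use Mourre's method of differential inequalities \cite{Mou}. For
$0<\varepsilon\le1$, let $T_\varepsilon:=\cL-z-\ii\varepsilon M$, and consider
the equation $T_\varepsilon\phi=\xi$. Taking the imaginary part of its inner
product with $\cD^r\phi$, and using Lemma \ref{T:positive}, gives
\begin{equation}\label{E:apriori}
\varepsilon\ip{\phi}{\cD^{r+1}\phi}\le|\ip{\xi}{\phi}|+C_r\ip{\phi}{\cD^r\phi},
\qquad r=0,1,2,\ldots,
\end{equation}
with $C_0=0$. The compressions of $T_\varepsilon$ to bounded degree are
invertible, and their solutions satisfy the same estimates. Passing to the
limit yields a solution $\phi_\varepsilon$ in the domain of every power of
$\cD$. On this domain $\|T_\varepsilon x\|\ge(\im z)\|x\|$, so
$\phi_\varepsilon$ is unique and continuous in $\varepsilon$. The same
statements hold for the solution $\phi_\varepsilon'$ of
$T_\varepsilon^*\phi_\varepsilon'=\xi$.

Let $F(\varepsilon):=\ip{\xi}{\phi_\varepsilon}=\ip{\phi_\varepsilon'}{\xi}$. By
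\eqref{E:apriori} with $r=0,1$ and the Cauchy--Schwarz inequality,
\[\|\phi_\varepsilon\|^2\le\varepsilon^{-1}|F|,\qquad
\|\cD^{3/4}\phi_\varepsilon\|^2\le C\varepsilon^{-3/2}|F|,\]
and likewise for $\phi_\varepsilon'$. The resolvent identity gives
$F'=\ii\ip{\phi_\varepsilon'}{M\phi_\varepsilon}$. With $A:=\ii(L-L^*)$, we have
\[2M=\ii[\cL,A]=\ii[T_\varepsilon,A]-\varepsilon[M,A],\qquad[M,A]\prec C\cD^{3/2}.\]
Therefore
\[2|F'|\le\|A\xi\|\big(\|\phi_\varepsilon\|+\|\phi_\varepsilon'\|\big)
+C\varepsilon\|\cD^{3/4}\phi_\varepsilon'\|\,\|\cD^{3/4}\phi_\varepsilon\|
\le C\varepsilon^{-1/2}(1+|F|).\]
Also $|F(1)|^2\le\|\phi_1\|^2\le|F(1)|$. By Gronwall's inequality, $|F|\le C$
uniformly in $\varepsilon$ and $z$. As $\varepsilon\to0$, the vectors
$\phi_\varepsilon$ are bounded by $1/\im z$. By essential self-adjointness,
their only weak limit point is $(\cL-z)^{-1}\xi$, and this completes the proof.
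\end{proof}

\section{The local limit and an uncertainty principle}\label{S:limit}

Consider a dominated ensemble of unit vectors, together with arbitrary random
vectors $V_{l,j}$ in the unit ball of $\R^3$, for $l\in\N$ and $j\le n$. Let
$\cA$ be obtained from $\cA_0$ by adjoining central self-adjoint variables
$V_l^a$, with $\nabla_u^cV_l^a:=0$. For $x\in\cA$, define $x_j$ by also
substituting $V_{l,j}$ for $V_l$, and put $\overline x:=\frac1n\sum_jx_j$.

If $q$ is a polynomial in the functions $\omega\mapsto\omega(x)$ on the dual of
$\cA$, let $\widehat q$ be the matrix obtained by replacing each $\omega(x)$ by
$\overline x$. By \eqref{E:calculus} and \eqref{E:L1}, the order of the factors
does not matter in the limit. Fix an ultrafilter along which $n\to\infty$.
Then $q\mapsto\lim\bE\ip{\psi}{\widehat q\psi}$ is a positive functional on a
commutative algebra with bounded generators. By the spectral theorem, there is
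a probability measure $\mathsf P$ with
\[\lim\bE\ip{\psi}{\widehat q\psi}=\int q\,d\mathsf P.\]
We will repeatedly use the following consequence: for real $q$,
\begin{equation}\label{E:transfer}
\text{if }\lim\bE\ip{X\psi}{\widehat qX\psi}\ge0\text{ for all }X=\widehat p,
\quad\text{then }q\ge0\text{ on the support of }\mathsf P.
\end{equation}
For example, the support consists of states on $\cA$ for which $|V_l|\le1$.
Note also that $(Z,X\psi)$ is a dominated ensemble. Indeed, $X$ is a finite sum
of averages of unitaries $U(Z)$ with bounded random coefficients, so
$X\psi\psi^*X^*$ is at most a constant times the corresponding sum of averages
of $U\psi\psi^*U^*$.

Let $\cS$ be the closure, under pointwise convergence, of the union of the
supports of all such measures $\mathsf P$. It is a compact set of states.

\begin{prop}\label{T:limit}
For each $\omega\in\cS$ there are a self-consistent precession $R$, and random
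vectors $V_l$ and $\mu$ in the unit ball of $\R^3$, on a probability space
generated by $R$ and the $V_l$, such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item\label{P:bias} $\omega(V_l\cdot\sigma(l))=\E[V_l\cdot R(l)\mu]$.
\item\label{P:uncertainty} Let $\nabla_u^c$ act as a derivation on polynomials
in the entries of the $R(t)$ and $V_l$ by
\begin{equation}\label{E:nabla-R}
\nabla_u^cR(t)=\ind{u<t}\,R(t)\big(R(u)^Te_c\big)^\times,\qquad\nabla_u^cV_l=0.
\end{equation}
For every such polynomial $f$, every square-integrable random vector $w$, and
all $b,c$,
\[\left|\int_0^\infty\E\big[e_b\cdot R(u)(w\times\mu)\big]\,\E[\nabla_u^cf]\,du\right|
\le C\,(\E|w|^2)^{1/2}(\E|f|^2)^{1/2}.\]
\end{enumerate}
\end{prop}

The vector $\mu$ is the polarization at time zero of a typical spin, given its
field and the $V_l$. The operator $\nabla_u^c$ is the derivative with respect
to $h^c(u)$. Part \ref{P:uncertainty} thus says that the law of the field has
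finite Fisher information in certain directions determined by $\mu$, even when
the $V_l$ are known.

\begin{proof}
We derive four conditions on the support of any $\mathsf P$, and then
interpret them.

\smallskip\noindent\emph{Step 1: continuity and the trace property.}
By \eqref{E:motion}, on the event $\|Z\|\le C\sqrt n$ we have
$\frac1n\sum_j(\sigma_j^a(t)-\sigma_j^a(s))^2\le C|t-s|^2$. So by
\eqref{E:transfer},
\begin{equation}\label{E:lipschitz}
\omega\big((\sigma^a(t)-\sigma^a(s))^2\big)\le C|t-s|^2.
\end{equation}
Let $\mathsf P_0$ be the limit measure for $\E\tau$ on the states of $\cA_0$,
along the same ultrafilter. By \eqref{D:dominated}, the law of
$\omega|_{\cA_0}$ under $\mathsf P$ is at most $K\mathsf P_0$. So conditions
which involve only $\cA_0$ may be checked for $\E\tau$, with $X$ free of the
$V_l$. For $x,y\in\cA_0$, \eqref{E:calculus} gives
$\E\tau(X^*[x_j,y_j]X)=\E\tau(y_j[XX^*,x_j])\to0$. Hence
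\begin{equation}\label{E:trace}
\omega(xy)=\omega(yx),\qquad x,y\in\cA_0.
\end{equation}
By \eqref{E:lipschitz} and \eqref{E:trace}, the time integrals below are
approximated by Riemann sums uniformly in $\omega$. By \eqref{E:motion}, the
corresponding matrix integrals are approximated in $\|\cdot\|_2$ uniformly in
$n$. Thus \eqref{E:transfer} applies to them, and the conditions which we
obtain extend to all of $\cS$.

\smallskip\noindent\emph{Step 2: the equation of motion.}
For $y\in\cA_0$, put
\[G(s,u):=\frac13\sum_b\omega\big(\sigma^b(s)\sigma^b(u)\big),\qquad
\Lambda_s^c(y):=\int_0^\infty G(s,u)\,\omega(\nabla_u^cy)\,du.\]
Gaussian integration by parts gives
\[\frac1n\sum_j\E\tau\big(X^*h_j^c(s)y_jX\big)
=\frac1{3n^2}\sum_{i\ne j}\sum_b\E\tau\Big(\sqrt{3n}\,
\frac{\partial}{\partial Z_{ji}^{cb}}\big[X^*\sigma_i^b(s)y_jX\big]\Big).\]
We evaluate the right side by \eqref{E:calculus}. The derivatives of
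$X=\widehat p$ and $X^*$ are negligible. The derivative of $\sigma_i^b(s)$
produces a factor $\omega(\nabla_u^b\sigma^b(s))$ in the limit, and this is zero
by \eqref{E:trace}. The derivative of $y_j$ gives the limit
$\int|p|^2\Lambda_s^c(y)\,d\mathsf P_0$.

The inequality in \eqref{E:motion} and \eqref{E:transfer} now give
$\re\Lambda_s^c(y)\le C+\omega(y^*y)$ for all $y$. Rescaling $y$, and using
also the differential equation in \eqref{E:motion}, we obtain
\begin{equation}\label{E:stein}
\begin{gathered}
|\Lambda_s^c(y)|\le C\omega(y^*y)^{1/2},\\
\omega\big((\sigma^a(t)-\sigma^a(0))y\big)
=\sum_{c,d}\epsilon_{acd}\int_0^t\Lambda_s^c\big(\sigma^d(s)y\big)\,ds,
\end{gathered}
\end{equation}
where $\epsilon_{acd}$ is the alternating symbol.

\smallskip\noindent\emph{Step 3: the uncertainty inequality.}
Let $x,f\in\cA$ be self-adjoint, and let
\[Y:=n^{-3/2}\sum_{i\ne j}Z_{ji}^{cb}\,\ii[x_i,f_j].\]
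If $\|Z\|\le C\sqrt n$, then $\pm Y\le C(\overline{x^2}+\overline{f^2})$ by the
Cauchy--Schwarz inequality. Expand $x$ and $f$ in monomials in the $V_l$; these
supply the coefficients $u_i$ and $v_j$ in Lemma \ref{T:parts}. That lemma,
applied to $X\psi$, shows that in $\ip{X\psi}{YX\psi}$ we may replace
multiplication by $Z_{ji}^{cb}$ with differentiation, holding the $V_{l,j}$
fixed. The error tends to zero in mean, and the new matrix is uniformly
bounded. So the event $\|Z\|>C\sqrt n$ is negligible. Evaluating the
derivatives by \eqref{E:calculus}, using \eqref{E:transfer}, and rescaling $x$
and $f$ gives
\begin{multline}\label{E:uncertainty}
\left|\int_0^\infty\Big\{\omega\big(\ii[x,\sigma^b(u)]\big)\,\omega(\nabla_u^cf)
+\omega(\nabla_u^bx)\,\omega\big(\ii[\sigma^c(u),f]\big)\Big\}\,du\right|\\
\le C\,\omega(x^2)^{1/2}\omega(f^2)^{1/2}.
\end{multline}

\smallskip\noindent\emph{Step 4: the field is classical and Gaussian.}
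Fix $\omega\in\cS$, and let $\mathcal M$ be the tracial von Neumann algebra
which it defines from $\cA_0$. By \eqref{E:stein},
$\Lambda_s^c(y)=\omega(h^c(s)y)$ for a self-adjoint $h^c(s)\in L^2(\mathcal M)$,
which is bounded and weakly continuous in $s$. Since $\nabla_u^c$ is a
derivation and $\omega$ is a trace, $\Lambda_s^c$ vanishes on commutators. So
$h^c(s)$ lies in $L^2$ of the center of $\mathcal M$, and we may regard $h$ as
a measurable classical process. The second part of \eqref{E:stein} says that
$\sigma(t)=\sigma(0)+\int_0^th(s)\times\sigma(s)\,ds$. Solving \eqref{D:R}
pathwise, we get
\begin{equation}\label{E:R-sigma}
\sigma(t)=R(t)\sigma(0),\qquad
R^{ab}(t)=\tfrac12\big(\sigma^a(t)\sigma^b(0)+\sigma^b(0)\sigma^a(t)\big).
\end{equation}
The second formula represents the entries of $R(t)$ by elements of $\cA_0$.
For central $w$ we have
\begin{equation}\label{E:cross}
\tfrac{\ii}{2}[w\cdot\sigma(0),\sigma(t)]=R(t)\big(w\times\sigma(0)\big),
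\end{equation}
so $\nabla_u^c$ acts on these elements by \eqref{E:nabla-R}. Hence for
polynomials $f$ in $R$,
\begin{equation}\label{E:classical-stein}
\E[h^c(s)f]=\int_0^\infty G(s,u)\,\E[\nabla_u^cf]\,du.
\end{equation}
By summing a power series, the same holds for $e^{\ii f}$.

For a partition $(t_k)$ of $[0,t]$, consider the polynomial
$\frac12\sum_k\tr[(e_a^\times)^TR(t_{k+1})R(t_k)^T]$. As the mesh tends to
zero, it converges almost surely to $\int_0^th^a$, and its image under
$\nabla_u^c$ converges boundedly to $\delta_{ac}\ind{u<t}$. Let
$Y=\sum_a\int\theta_ah^a$ for real step functions $\theta_a$, and let
$v:=\sum_a\iint\theta_a(s)G(s,u)\theta_a(u)\,ds\,du$. It follows from
\eqref{E:classical-stein} that
$\E[Ye^{\ii\lambda Y}]=\ii\lambda v\,\E e^{\ii\lambda Y}$ for all real $\lambda$.
So $Y$ is centered Gaussian with variance $v$. Thus the $h^c$ are independent
Gaussian processes with covariance $G$, and by \eqref{E:R-sigma}, $R$ is a
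self-consistent precession.

\smallskip\noindent\emph{Step 5: adjoining the $V_l$.}
The $V_l$ are central and bounded, so an element of $\cA_0$ which vanishes in
$\mathcal M$ also vanishes in the GNS representation of $\omega$ on $\cA$. In
that representation, the entries of the $R(t)$ and $V_l$ are therefore
central. Their joint spectral measure is the required probability space. By the
Radon--Nikodym theorem, there is a random vector $\mu$ with $|\mu|\le1$ and
$\omega(f\sigma(0))=\E[f\mu]$ for all polynomials $f$ in $R$ and $V$. This
gives part \ref{P:bias}.

For part \ref{P:uncertainty}, let $f$ and the components of $w$ be real
polynomials. Apply \eqref{E:uncertainty} to self-adjoint representatives of $f$
and of $x=w\cdot\sigma(0)$. The second term in the integral vanishes because
$f$ is central, the first is evaluated by \eqref{E:cross}, and
$\omega(x^2)=\E|w|^2$. General $w$ follow by density.
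\end{proof}

\section{Unpredictability at long times}\label{S:prediction}

A change in the field near time $s$ rotates the spin at all later times and at
no earlier ones. On the other hand, the uncertainty principle expresses the
effect of this change as an inner product of bounded vectors. We show that the
two facts are incompatible unless the $V_l$ fail to predict the spin. The
argument is a form of Grothendieck's double limit criterion \cite{Gro}.

\begin{prop}\label{T:prediction}
For each $\omega\in\cS$, $\omega(V_l\cdot\sigma(l))\to0$ as $l\to\infty$.
\end{prop}

\begin{proof}
We work on the probability space of Proposition \ref{T:limit}. Let
$W_l:=R(l)^TV_l$, so that $\omega(V_l\cdot\sigma(l))=\E[W_l\cdot\mu]$. If the
conclusion fails, then along a subsequence $W_l$ converges weakly in $L^2$ to
some $W$ with $|W|\le1$ and $\E[W\cdot\mu]\ne0$. Choose measurably a unit
vector $e$ orthogonal to both $\mu$ and $W$, and put
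\[p:=|\mu|^2|W|^2e,\qquad w_0:=|W|^2\mu\times e,\qquad y_0:=|\mu|^2W\times e.\]
Then $p=w_0\times\mu=y_0\times W$ and $\E|p|^2>0$. For $s,u\ge0$, let
\[\chi_s(u):=\E\big[R(s)p\cdot R(u)p\big].\]
These functions are uniformly Lipschitz, and by \eqref{E:bessel} they are
bounded in $L^2[0,\infty)$. Since $\chi_s(s)=\E|p|^2$, and since
$\chi_s(u)=\chi_u(s)$, it follows that
\begin{equation}\label{E:chi}
\inf_s\|\chi_s\|_{L^2}>0,\qquad\lim_{s\to\infty}\chi_s(u)=0\quad\text{for each }u.
\end{equation}

Apply Proposition \ref{T:limit}\ref{P:uncertainty} with
$w=(e_b\cdot R(s)p)\,w_0$, and sum over $b$. By the Riesz representation
theorem, there are random variables $\ell_s^c$, bounded in $L^2$ uniformly in
$s$, such that for all polynomials $f$,
\begin{equation}\label{E:score}
\int_0^\infty\chi_s(u)\,\E[\nabla_u^cf]\,du=\E[\ell_s^cf].
\end{equation}
Fix $\eta\in(0,1)$, and choose polynomial vectors $z$ and $y$ within $\eta$ of
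$p$ and $y_0$ in $L^4$. Put $g_s^c:=(e_c\cdot R(s)z)\,y$. We apply
\eqref{E:score} to $f=g_s^c\cdot W_l$ and sum over $c$. By \eqref{E:nabla-R},
\[\sum_cg_s^c\cdot\nabla_u^cW_l=\ind{u<l}\,R(s)z\cdot R(u)(y\times W_l).\]
The Leibniz rule therefore gives
\begin{equation}\label{E:key}
\int_0^l\chi_s(u)\,\E\big[R(s)z\cdot R(u)(y\times W_l)\big]\,du=\E[\zeta_s\cdot W_l],
\end{equation}
where
\[\zeta_s:=\sum_c\Big(\ell_s^cg_s^c-\int_0^\infty\chi_s(u)\nabla_u^cg_s^c\,du\Big)\]
does not depend on $l$. For every $t$,
\[\int_0^\infty\chi_s(u)\nabla_u^cR(t)\,du
=R(t)\Big(\int_0^t\chi_s(u)R(u)^Te_c\,du\Big)^\times,\]
and by \eqref{E:bessel} this is bounded in $L^2$ uniformly in $s$ and $t$. Since
$g_s^c$ is a fixed polynomial in $R(s)$ and finitely many other bounded
variables, the $\zeta_s$ are bounded in $L^2$.

We now take limits in \eqref{E:key} in both orders. For fixed $l$, the left
side tends to zero as $s\to\infty$, by \eqref{E:chi}. Every weak limit point of
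$\zeta_s$ is thus orthogonal to all of the $W_l$, and hence to $W$. So
$\E[\zeta_s\cdot W]\to0$.

For fixed $s$, let $l\to\infty$ along the subsequence. Then
$\chi_s\ind{[0,l]}\to\chi_s$ in $L^2[0,\infty)$. By \eqref{E:bessel}, the other
factor in \eqref{E:key} converges weakly in $L^2[0,\infty)$ to
\[\widetilde\chi_s(u):=\E\big[R(s)z\cdot R(u)(y\times W)\big].\]
It follows that
\[\int_0^\infty\chi_s(u)\widetilde\chi_s(u)\,du=\E[\zeta_s\cdot W]
\xrightarrow{s\to\infty}0.\]
By \eqref{E:bessel} again, $\|\widetilde\chi_s-\chi_s\|_{L^2}\le C\eta$, with
$C$ independent of $s$ and $\eta$. So $\limsup_s\|\chi_s\|_{L^2}^2\le C\eta$.
Since $\eta$ is arbitrary, this contradicts \eqref{E:chi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:depolarization}]
The functions $b_l(\omega):=\omega(V_l\cdot\sigma(l))$ are continuous and
bounded by $1$ on the compact set $\cS$. By Proposition \ref{T:prediction} and
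dominated convergence, they tend to zero weakly in $C(\cS)$. By Mazur's lemma,
there are $T\in\N$ and a convex combination $\sum_{l\le T}\lambda_lb_l$ which is
at most $\gamma$ on all of $\cS$.

Given a dominated ensemble of unit vectors, let $V_{l,j}$ be a unit vector in
the direction of $\ip{\psi}{\sigma_j(l)\psi}$. Along every ultrafilter,
\[\lim\sum_{l\le T}\lambda_l\,\bE\,\mathfrak m_l(\psi)
=\int\sum_{l\le T}\lambda_lb_l\,d\mathsf P\le\gamma.\]
This proves Theorem \ref{T:depolarization}, and with it Theorem \ref{T:main}.
\end{proof}

\section{Concluding remarks}\label{S:remarks}
\begin{enumerate}[label=\arabic*.,leftmargin=.25in]
\item The random choice of basis within degenerate eigenspaces was used only
to pass from a random set to a fixed one, and the eigenvalue equation was used
only to compare $p_\psi^l(\cX)$ with $p_\psi^0(\cX)$. Thus \eqref{E:profile}
holds for every measurable choice of eigenbasis. More generally, it holds for
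every orthonormal basis whose vectors have energy variance tending uniformly
to zero.

\item The compactness argument gives no rate of convergence in Theorem
\ref{T:main}, and no explicit value for $\epsilon$ or $c$. One expects that
$S_A=(1-o(1))|A|$ all the way up to $|A|=n/2$, as for a uniformly random
vector. We do not prove this. The measurements of Section \ref{S:entropy} must
involve many more than $|A|$ qubits, but only a small fraction of the system.

\item The proof uses the complete graph in an essential way: all of the spins
see the same macroscopic environment, and the field at each site is
asymptotically Gaussian. For the nearest-neighbor chain of \cite{KLW,BM}, a
volume law for intervals would rule out many-body localization of the typical
eigenvectors, and our argument does not address that question.
\end{enumerate}

\end{document}
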